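\documentclass[11pt,fleqn,titlepage]{report}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\PN}{\mathcal{P}_N}
\newcommand{\Index}{\operatorname{Index}}
\newcommand{\Ind}{\operatorname{Ind}_{\rm t}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Neg}{\operatorname{Neg}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\QED}{\hfill$\Box$\medskip}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

\begin{document}

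\title{The Atiyah--Singer Formula for Subelliptic Operators\\
beyond Maximal Hypoellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\Large\bf Abstract}\end{center}

\noindent
Index formulas of Atiyah--Singer type are known for maximally hypoelliptic
operators. They rest on a filtration of the vector fields and on representations
of nilpotent groups. In general the class that enters the formula is found by
inverting an isomorphism in analytic $K$-theory.

We prove the Atiyah--Singer formula for a strictly larger class of differential
operators on closed manifolds, defined by subelliptic estimates alone. From a
finite jet of the operator at each point we write down a finite Hermitian matrix.
The negative eigenspaces of these matrices form a vector bundle, which carries an
explicit elliptic symbol with the same index as the operator. For Rockland
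operators on an arbitrary filtered manifold, the matrix can be computed from the
model operators only.

The proof combines the idea of Kasparov's Poincar\'e duality with a Galerkin
approximation.

\tableofcontents

\chapter{Introduction}

The subject of this paper is the Fredholm index of a differential operator $P$ on
a closed manifold $M$, when $P$ is not elliptic but obeys subelliptic estimates.
The starting point is a theorem of van Erp [Er1]. If $M$ is a contact manifold,
and the model operators of $P$ are Rockland operators on the Heisenberg group, then
\[ \Index P=\int_{T^*M}\Ch(\Psi[\sigma_H(P)])\wedge\Td(M). \]
Here $[\sigma_H(P)]$ lies in the $K$-theory of a noncommutative $C^*$-algebra, and
$\Psi$ inverts a Connes--Thom isomorphism. This raises two questions. For which
operators does such a formula hold? And how does one write down the class in
$K^0(T^*M)$?

On the first question, Mohsen extended the theorem to filtered manifolds [Mo1]
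(see also Kasparov [Ka2]), and then to all {\em $*$-maximally hypoelliptic}
operators [Mo2], using the calculus of [AMY]. This is the most general result in
this line that we know of. The class in [Mo2] is obtained by inverting a localized
Connes--Thom map, one stratum of representations at a time. An older theorem of
H\"ormander [Ho2] treats hypoelliptic symbols of type $(\rho,\delta)$, a condition
that already fails for the sublaplacian.

The second question is well understood on contact manifolds [Er2], [BE], [GE1],
also in the presence of a group action [GE2]. Goffeng and Kuzmin [GK] treat
filtered manifolds whose osculating groups are mutually isomorphic and satisfy a
hypothesis on flat coadjoint orbits. On a general filtered manifold, [Mo1] gives a
representative that consists of operators on infinite dimensional Hilbert spaces.

We make progress on both questions by dispensing with the symbolic calculus. We
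call $P$ {\em subelliptic} if its smooth vectors are smooth sections, and if
commutators with functions are weaker than $P$ by a fractional power, the same
being required of the adjoint (Definition \ref{def:sub}). No filtration is
involved. Every $*$-maximally hypoelliptic operator is subelliptic. So is every
system that, together with its adjoint, is hypoelliptic with loss of less than one
derivative. There are subelliptic operators of any prescribed index that are not
maximally hypoelliptic for any filtration.

At $x\in M$ we replace the coefficients of $P$ by Taylor polynomials, rescale, and
couple the result to Clifford multiplication by the position vector on $T_xM$. This
gives an odd operator $A_x$. On a finite dimensional graded space
$V_x=V_x^+\oplus V_x^-$ of polynomials we consider the Hermitian form
\[ L_x(u)=\|A_xu^++u^-\|^2-\|A_xu^--u^+\|^2 . \]
When the degree of the polynomials is large this form is nondegenerate, and its
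negative subspaces $W_x$ form a vector bundle. If $\Pi^-$ is the projection onto
$V^-$ and $c$ is a Clifford action on $V$, specified below, then
\[ \sigma(x,\xi)=\Pi^-\,(|\xi|-c(\xi))\;\colon\;W_x\to V_x^- \]
is an ordinary elliptic symbol. We prove that
\[ \Index P=\int_{T^*M}\Ch(\sigma)\wedge\Td(M), \]
and that the corresponding formula holds when $P$ is twisted by a vector bundle.
For a Rockland operator on any filtered manifold, the Taylor polynomials can be
replaced by the model operators. On a contact manifold $\Ch(\sigma)$ is then the
class $\Ch(\Psi[\sigma_H(P)])$ of [Er1].

Several ingredients come from earlier work. Pairing an operator with a Bott
element near the diagonal is the method of Kasparov's Poincar\'e duality [Ka1];
he applies it to filtered manifolds in [Ka2]. A product with an auxiliary operator
on each osculating group is also the main device of [Mo1]. The form $L_x$ is a
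version of the Cayley transform used in [Er1]. Reading off an index from the
signature of a finite matrix is the idea of the spectral localizer of Loring and
Schulz-Baldes [LS]; see [Kd] for a version in $KK$-theory and [SB] for one with
localization in phase space. For the $K$-homology of higher order operators see
[Fr]. Our contribution is to show that subelliptic estimates suffice to reduce the
duality pairing to a finite matrix that depends on a finite jet at a single point.

The result has limits. The degree that is required depends on the constants in the
estimates, so the matrices may be very large, and the closed formulas of [BE] and
[GK] are more convenient where they apply. For a singular filtration our matrix
uses jets, whereas [Mo2] uses only the principal symbol. We do not treat
pseudodifferential operators, nor hypoelliptic operators that violate the
commutator estimate.

\medskip
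Chapter \ref{ch:sub} describes the class of operators. A reader who is mainly
interested in the formula can go from section \ref{sec:est} directly to Chapter
\ref{ch:index}. The symbol is constructed in sections \ref{sec:symbol} and
\ref{sec:model}. The main result is Theorem \ref{MAIN} in section \ref{sec:tind},
and the analysis behind it is done in section \ref{sec:tech}.

\chapter{Subelliptic operators on closed manifolds}\label{ch:sub}

\section{Index theory}\label{sec:index}

Throughout, $M$ is a closed Riemannian manifold of dimension $n\ge1$, and we
identify $T^*M$ with $TM$. Let $\Lambda_x=\Lambda_x^{\rm ev}\oplus\Lambda_x^{\rm odd}$
be the exterior algebra of $T_xM\otimes\CC$. For $w\in T_xM\otimes\CC$ put
\[ \cl(w)=(w\wedge\cdot\,)+(w\wedge\cdot\,)^* . \]
This operator on $\Lambda_x$ is odd, self-adjoint and real linear in $w$, and
$\cl(w)^2=|w|^2$.

Recall from [AS] the topological index $\Ind\colon K^0(T^*M)\to\ZZ$. One embeds $M$
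in $\RR^q$ and composes three maps: the Thom isomorphism for the pull-back of the
complexified normal bundle, extension by zero from an open subset of $T^*\RR^q$,
and the inverse of the Bott isomorphism. The Bott class is
$\cl(v+i\xi)\colon\Lambda^{\rm ev}\to\Lambda^{\rm odd}$, where $v$ is position and
$\xi$ is momentum. In cohomological terms,
\[ \Ind(\alpha)=\int_{T^*M}\Ch(\alpha)\wedge\Td(M). \]
Here $\Td(M)$ is the Todd class of $TM\otimes\CC$, and the usual sign $(-1)^n$ is
absorbed in the orientation of $T^*M$.

Let $(X,X_0)$ be a compact pair. A norm continuous family of Fredholm operators
between Hilbert bundles over $X$, invertible over $X_0$, has an index in
$K^0(X,X_0)$ [Se]. This index is natural, additive and homotopy invariant, and it
changes sign under adjoints. For bundles of finite rank it is the usual difference
class.

We need a variant for Hermitian forms. Let $\gamma$ be a self-adjoint involution of
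a Hilbert space $H$, with eigenspaces $H^\pm$. A bounded self-adjoint operator $L$ is
{\em $\gamma$-definite} if $\pm\ang{Lu,u}\ge c\|u\|^2$ for $u\in H^\pm$, with
$c>0$. This is a convex condition. We write $\Neg(L)$ for the negative spectral
subspace of $L$.

\begin{lemma}\label{lem:def}
A $\gamma$-definite operator $L$ is invertible, and the orthogonal projection
$\Neg(L)\to H^-$ is an isomorphism.
\end{lemma}
{\bf Proof.} Invertibility follows from ${\rm Re}\ang{Lu,\gamma u}\ge c\|u\|^2$. If
$u\in\Neg(L)$, then $\ang{Lu,u}\le0$ forces $\|u^+\|\le C\|u^-\|$. So the projection
is bounded below. A vector in $H^-$ orthogonal to its range lies in the positive
spectral subspace, and is therefore zero. \QED

Suppose that $L$ is a norm continuous family over $X$ of invertible self-adjoint
operators, that $L-\gamma$ is compact, and that $L$ is $\gamma$-definite over $X_0$.
The projections $\Neg(L)\to H^-$ are Fredholm, and we denote their index by
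\[ [L]\in K^0(X,X_0). \]
It is invariant under homotopies of such families. In finite rank it depends only
on the Hermitian form $\ang{Lu,u}$, because the inner products that make $H^+$
orthogonal to $H^-$ form a convex set.

\section{Subelliptic estimates}\label{sec:est}

Let $E,F$ be Hermitian bundles with unitary connections, and let
$P\colon\Gamma^\infty(E)\to\Gamma^\infty(F)$ be a differential operator of order at
most $m$, where $m\ge1$. With $P^t$ the formal adjoint, put
\[ S=E\oplus F,\qquad
\gamma_S=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
D=\begin{pmatrix}0&P^t\\P&0\end{pmatrix}. \]
Unlabelled norms are $L^2$ norms, and $H^q$ denotes the ordinary Sobolev space.

\begin{definition}\label{def:sub}
The operator $P$ is {\em subelliptic} if it has the following two properties.

{\rm (S1)} If $u$ is a distribution with $D^ju\in L^2$ for all $j\ge0$, then $u$ is
smooth.

{\rm (S2)} There is an $\epsilon\in(0,1]$ such that for each $f\in C^\infty(M)$ and
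all smooth $u$,
\[ \|[D,f]u\|\le C_f\,(\|Du\|+\|u\|)^{1-\epsilon}\,\|u\|^{\epsilon}. \]
\end{definition}
Property (S2) is automatic for first order operators. It is an operator version of
the inequality $|\partial^\alpha P(\xi)|\le C(1+|P(\xi)|)^{1-\epsilon}$,
$\alpha\ne0$, that is satisfied by hypoelliptic polynomials ([Ho1], section 11.1).

\begin{lemma}\label{lem:reg}
Assume {\rm (S1)}. Then $D$ is essentially self-adjoint, its closure has compact
resolvent and smooth eigenvectors, and there is a $\nu>0$ with
\begin{equation}\label{eq:nu}
\|u\|_{H^{m+1}}\le C\,\|(1+D^2)^{\nu/2}u\| .
\end{equation}
In particular, the closure of $P$ is Fredholm.
\end{lemma}
{\bf Proof.} An $L^2$ solution of $Du=\pm iu$ is smooth, hence zero. So the closure,
which we also call $D$, is self-adjoint. By (S1) the Fr\'echet spaces
$\bigcap_j\Dom D^j$ and $\Gamma^\infty(S)$ coincide, and by the open mapping theorem
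they have the same topology. This gives (\ref{eq:nu}). By the Rellich lemma
$(1+D^2)^{-\nu/2}$ is compact, and hence so is the resolvent. \QED

For $0<t\le1$ we write
\[ s=tD,\qquad \|u\|_s^2=\|su\|^2+\|u\|^2 . \]

\begin{lemma}\label{lem:comm}
If $P$ is subelliptic, smooth functions preserve $\Dom D$, and
\[ \|[s,f]u\|\le C\,t^\epsilon\,\|f\|_{C^m}\,\|u\|_s \]
with $C$ independent of $t$, $f$ and $u$.
\end{lemma}
{\bf Proof.} Embed $M$ in $\RR^q$, with coordinates $z$, and extend $f$ by a tubular
retraction. To compute $[D,f]u$ at $x$ we may replace $f$ by its Taylor polynomial
of degree $m$ at $x$. Expanding the powers of $z-z(x)$ gives
\[ [D,f]=\sum_{0<|\alpha|\le m}f_\alpha\,[D,z^\alpha],\qquad
\sup|f_\alpha|\le C\|f\|_{C^m}. \]
Apply (S2) to the finitely many functions $z^\alpha$ and multiply by $t$. This
proves the estimate for smooth $u$, and the rest follows by closure. \QED

\section{Maximally hypoelliptic operators}\label{sec:max}

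We recall the setting of [AMY] and [Mo2]. A {\em filtration} is a chain of finitely
generated $C^\infty(M)$-modules of vector fields
\[ \FF^1\subseteq\cdots\subseteq\FF^\ell=\Gamma^\infty(TM),\qquad
[\FF^i,\FF^j]\subseteq\FF^{i+j}. \]
An operator has {\em weight} at most $j$ if it is a sum of monomials
$\phi\nabla_{X_1}\cdots\nabla_{X_l}$, where $\phi$ is a bundle map,
$X_i\in\FF^{j_i}$ and $\sum j_i\le j$. There is a scale of Hilbert spaces $H^q_\FF$,
with $H^0_\FF=L^2$ and intersection $\Gamma^\infty$, such that an operator of weight
$j$ is bounded from $H^q_\FF$ to $H^{q-j}_\FF$. An operator $P$ of weight $d\ge1$ is
{\em $*$-maximally hypoelliptic} if $Du\in H^q_\FF$ implies $u\in H^{q+d}_\FF$, for
all $q$.

\begin{proposition}\label{prop:max}
A $*$-maximally hypoelliptic operator of weight $d$ is subelliptic, with
$\epsilon=1/d$. For every operator $B$ of weight at most $j$,
\begin{equation}\label{eq:max}
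\|Bu\|\le C\,\|(1+D^2)^{j/2d}u\| .
\end{equation}
\end{proposition}
{\bf Proof.} If $u,Du,\ldots,D^ju\in L^2$ then $u\in H_\FF^{jd}$, by induction. This
gives (S1), so Lemma \ref{lem:reg} applies. For (\ref{eq:max}) we use an argument
from the last section of [Er1]. The inclusion $\Dom D^{2j}\subseteq H^{2jd}_\FF$ is
continuous by the closed graph theorem, and $(B^tB)^d$ has weight $2jd$. Hence
\[ \|\,|\bar B|^{2d}u\|\le C\|(1+D^2)^ju\| \]
for smooth $u$, and by closure on $\Dom D^{2j}$. By Heinz's inequality [He], such an
estimate between positive self-adjoint operators persists when both are raised to
a power between $0$ and $1$. The power $1/2d$ gives (\ref{eq:max}). Finally,
$[D,f]$ has weight $d-1$, and H\"older's inequality for the spectral measure turns
(\ref{eq:max}) into (S2). \QED

If $\FF^j=\Gamma^\infty(T^jM)$ for subbundles $T^jM$, then $M$ is a {\em filtered
manifold}. Contact manifolds are examples with $\ell=2$. Orthogonal complements
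identify $T_xM$ with the graded nilpotent Lie algebra
$\bigoplus T^j_xM/T^{j-1}_xM$, and so, in exponential coordinates, with the
osculating group $G_x$. The dilation $\delta_r$ is multiplication by $r^j$ on the
$j$-th summand. The part of $P$ of weight $d$, with its coefficients frozen at $x$,
is an invariant operator $P_x$ on $G_x$, called the {\em model operator}. We say that
$P$ is a {\em Rockland operator} if, for every $x$, both $P_x$ and $P_x^t$ are
injective on the smooth vectors of each nontrivial irreducible unitary
representation of $G_x$. Rockland operators are $*$-maximally hypoelliptic [AMY].

On a filtered manifold we let $\exp$ be the exponential map of a connection on $TM$
that preserves the summands. The following fact expresses the smoothness of the
exponential charts for the tangent groupoid in [EY].

\medskip\noindent
(E) {\em For $X\in\FF^j$, the pull-back of $r^jX$ under $y\mapsto\exp_x(\delta_ry)$
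is smooth in $(x,y,r)$ up to $r=0$. At $r=0$ it is the invariant vector field on
$G_x$ defined by the class of $X(x)$ in $T_x^jM/T_x^{j-1}M$.}

\section{Operators that lose derivatives}\label{sec:loss}

We say that $P$ {\em loses at most $\delta$ derivatives} if, for distributions $u$
and all $q$, the condition $Du\in H^q$ implies $u\in H^{q+m-\delta}$.

\begin{proposition}\label{prop:loss}
The operator $P$ is subelliptic in each of the following cases.

{\rm (a)} $P$ loses at most $\delta<1$ derivatives.

{\rm (b)} $E=F$, $m\ge2$, the principal symbol $p_m$ is a nonnegative scalar, and
$P$ loses at most $\delta<3/2$ derivatives.
\end{proposition}
{\bf Proof.} Since $m-\delta>0$, (S1) follows by iteration. By the closed graph
theorem and interpolation, for $0\le q<m-\delta$ there is an $\epsilon>0$ with
\[ \|u\|_{H^q}\le C(\|Du\|+\|u\|)^{1-\epsilon}\|u\|^\epsilon . \]
In case (a) take $q=m-1$. In case (b), nonnegativity implies
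$|d_\xi p_m|^2\le Cp_m|\xi|^{m-2}$. Let $B=[P,f]$, and let $R$ have principal symbol
$|\xi|^{m-2}$. For large $C$ the operator $CR^tP-B^tB$, of order $2m-2$, has
nonnegative principal symbol. The sharp G\aa rding inequality ([Ho1], Theorem
18.1.14, in its version for systems) gives
\[ \|Bu\|^2\le C\|Pu\|\,\|u\|_{H^{m-2}}+C\|u\|^2_{H^{m-3/2}} . \]
The same holds for $P^t$. Now take $q=m-3/2$. \QED

Nothing is assumed here about the shape of the characteristic set. Maximal
hypoellipticity, by contrast, restricts it severely.

\begin{lemma}\label{lem:linear}
Suppose that $P$ has scalar principal symbol $p_m$, and is $*$-maximally
hypoelliptic for some filtration. Then the zero set of $p_m$ in each $T_x^*M$ is a
finite union of linear subspaces.
\end{lemma}
{\bf Proof.} Write $P$ as a finite sum of monomials $\phi B$, with
$B=\nabla_{X_1}\cdots\nabla_{X_l}$ of weight at most $d$. Each $B$ satisfies
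$\|Bu\|\le C(\|Pu\|+\|u\|)$. Test this on rapidly oscillating sections. If $l>m$, the
symbol of $B$ vanishes identically, so the zero sets of the $X_i$ cover $M$. The union
of their interiors is then dense, and $B=0$. If $l=m$, we get
$|\xi(X_1)\cdots\xi(X_m)|\le C|p_m(x,\xi)|$. Since $p_m$ is a linear combination of
these products, its zero set is their common zero set. \QED

\noindent{\bf Example.} Let $M$ be a compact quotient of the three dimensional
Heisenberg group by a lattice, with invariant frame $X,Y,T=[X,Y]$, and put
$\Delta_H=-X^2-Y^2$. For a smooth map $g\colon M\to SU(2)$, let $\alpha=1+g/2$ and
consider the $2\times2$ systems
\[ P_1=(\Delta_H+T^2)^2+T^3,\qquad P_2=\Delta_H+i\alpha T,\qquad P=P_1P_2 . \]
The operators $\Delta_H$ and $-iT$ commute with each other and with the Laplacian
$\Delta_H-T^2$. On a joint eigenvector, with eigenvalues $\lambda$ and $\tau$, the
operator $P_1$ equals $(\lambda-\tau^2)^2-i\tau^3$. For $\lambda+\tau^2\ge1$ this has
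modulus at least $c(\lambda+\tau^2)^{3/2}$. So $P_1$ loses at most one derivative,
and its index is zero.

The matrix $\alpha-j$ is invertible for every odd integer $j$. Hence $P_2$ is a
Rockland operator, and it loses at most one derivative [BG]. As the contact bundle
is trivial, the formula of [BE] gives $\Index P_2$ as a sum over odd $j$ of terms
$\pm\int_M\Ch(\alpha-j)$. Only $j=1$ contributes. Therefore
\[ \Index P=\Index P_2=\pm\deg g . \]

The characteristic sets $\Sigma_1,\Sigma_2$ of the factors are disjoint, and this
implies that $P$ also loses at most one derivative. Indeed, suppose $Pu\in H^q$.
Then $v=P_2u$ is in $H^{q+3}$, and microlocally in $H^{q+4}$ off $\Sigma_1$. So $u$ is
microlocally in $H^{q+5}$ off $\Sigma_2$. Let $\chi$ be a microlocal cutoff that is $1$
near $\Sigma_2$ and $0$ near $\Sigma_1$. Then
$P_2\chi u=\chi v+[P_2,\chi]u\in H^{q+4}$, so $\chi u\in H^{q+5}$, and thus
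$u\in H^{q+5}$. The same argument, with the roles of the factors exchanged, applies
to $P^t$.

The principal symbol of $P$ is $(\xi_1^2+\xi_2^2-\xi_3^2)^2(\xi_1^2+\xi_2^2)$. By
Proposition \ref{prop:loss}, $P$ is subelliptic. Its characteristic set contains a
round cone, so by Lemma \ref{lem:linear} it is not $*$-maximally hypoelliptic for any
filtration. Its index can be any integer.

\chapter{An index theorem for subelliptic operators}\label{ch:index}

\section{An elliptic symbol for a family of model operators}\label{sec:symbol}

Let $Q=\{Q_x\}$ be a smooth family of differential operators of order at most $m$,
where $Q_x$ maps $E_x$-valued functions of $y\in T_xM$ to $F_x$-valued functions. Fix
a positive integer $N$. Let $\PN$ be the space of functions
\[ (1-|y|^2)^m\,h(y),\qquad h\text{ a polynomial of degree at most }N, \]
on the unit ball $B\subset T_xM$. Extended by zero, these functions lie in $H^m$. The
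spaces
\[ V_x=\PN\otimes S_x\otimes\Lambda_x \]
form a vector bundle of finite rank. It carries the $L^2$ inner product, and the
grading $\gamma$ that is the product of $\gamma_S$ and the parity of forms. Define
\[ D_x=\begin{pmatrix}0&Q_x^t\\Q_x&0\end{pmatrix},\qquad
A_x=D_x\otimes1+10\,\gamma_S\otimes\cl(y),\qquad
c(\xi)=\gamma_S\otimes\cl(-i\xi). \]
(The constant $10$ is only a convenient choice.) The operators $A_x$, $c(\xi)$ and
$\gamma$ are symmetric and anticommute in pairs. The last two preserve $V_x$.

To any odd operator $A$ we attach the Hermitian form
\begin{equation}\label{eq:form}
L^A(u)=\|Au^++u^-\|^2-\|Au^--u^+\|^2=-\ang{\gamma(A-\gamma)u,(A-\gamma)u}.
\end{equation}
Let $L_x$ be the self-adjoint operator on $V_x$ that represents $L^{A_x}$. When $Q_x$
has polynomial coefficients, the matrix entries of this form are integrals of
polynomials over the unit ball.

\begin{definition}
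Suppose that $L_x$ is invertible for every $x$, and let $W_x=\Neg(L_x)$. The
{\em symbol} of the family $Q$ in degree $N$ is
\[ \sigma_Q(x,\xi)=\Pi^-\,(|\xi|-c(\xi))\;\colon\;W_x\to V^-_x , \]
where $\Pi^-=(1-\gamma)/2$.
\end{definition}
We identify $K^0(T^*M)$ with $K^0(B^*M,S^*M)$, where $B^*M$ and $S^*M$ are the unit
ball and sphere bundles. Let $L_{x,\xi}$ be the operator on $V_x$ that represents
the form (\ref{eq:form}) for $A=A_x+10c(\xi)$.

\begin{lemma}\label{lem:symbol}
For $|\xi|=1$ the operator $L_{x,\xi}$ is $\gamma$-definite. If every $L_x$ is
invertible, then so is every $L_{x,\xi}$, the symbol $\sigma_Q$ is elliptic, and
$[\sigma_Q]=[L_{x,\xi}]$ in $K^0(T^*M)$.
\end{lemma}
{\bf Proof.} Expanding (\ref{eq:form}) gives
\[ L_{x,\xi}=L_x+20\,c(\xi)+100\,|\xi|^2\gamma . \]
The remaining cross term is a multiple of ${\rm Re}\ang{c(\xi)\gamma A_xu,u}$, which
vanishes because $c(\xi)\gamma A_x$ is skew-symmetric. For $|\xi|=1$ and
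$u\in V_x^\pm$ we get $\pm\ang{L_{x,\xi}u,u}=\|A_xu\|^2+99\|u\|^2$. This is the first
claim.

Let $\omega$ be a unit covector, $c=c(\omega)$, and $C_\omega=\ker(c+1)\subset V_x$.
By (\ref{eq:form}), the involution $c$ anticommutes with $L_x$. So it exchanges $W_x$
with $W_x^\perp$, and it also exchanges $V_x^-$ with $V_x^+$. It follows that the
orthogonal projections $W_x\to C_\omega\to V_x^-$ are isomorphisms. Their composite
is $\frac12\sigma_Q(x,\omega)$, so $\sigma_Q$ is elliptic.

For $\rho>0$ the operator $L_{x,\rho\omega}$ is $c$-definite. By Lemma \ref{lem:def} it
is invertible, and $\Neg(L_{x,\rho\omega})$ projects isomorphically onto $C_\omega$.
Inverting this projection, we get isomorphisms
\[ W_x\to C_\omega\to\Neg(L_{x,\rho\omega}),\qquad 0\le\rho\le1 . \]
The composite is the identity at $\rho=0$, so it defines a bundle isomorphism over
$B^*M$. Thus $[L_{x,\xi}]$ is the class of the pair $(W,V^-)$ with the clutching map
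\[ W_x\to C_\omega\to\Neg(L_{x,\omega})\to V_x^- . \]
Now move $L_{x,\omega}$ to $c$ along a straight segment. The operators on it are
$c$-definite, and except for the endpoint $c$ they are $\gamma$-definite. So the
clutching map remains invertible, and it ends at $\frac12\sigma_Q$. \QED

\section{The model operators of a subelliptic operator}\label{sec:model}

Use $\exp_x$ as a chart near $x$. Parallel transport along rays, multiplied by the
square root of the Jacobian, identifies sections of $S$ near $x$ unitarily with
$S_x$-valued functions on a ball in $T_xM$. In this chart
\[ P=\sum_{|\alpha|\le m}h_\alpha(x;y)\,\partial_y^\alpha . \]
We consider two families $Q$. Each depends on the integer $N$.

\medskip\noindent
{\bf (I) Taylor polynomials.} Let $P$ be subelliptic, with exponents $\epsilon$ and
$\nu$ as in (S2) and (\ref{eq:nu}). Fix numbers $a,b$ and an integer $k$ with
\[ a>m/\epsilon,\qquad b>a\nu,\qquad k\ge m(2b+1). \]
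Let $h^{(k)}_\alpha$ be the Taylor polynomial of degree $k$ of $h_\alpha$ at $y=0$. Put
\[ Q_x=\sum_{|\alpha|\le m}r^{a-|\alpha|}\,h^{(k)}_\alpha(x;ry)\,\partial_y^\alpha,
\qquad r=N^{-1/b}. \]
The order $k$ of the jet does not depend on $N$.

\medskip\noindent
{\bf (II) Rockland model operators.} Let $P$ be a Rockland operator of weight $d$ on
a filtered manifold of depth $\ell$. Take $m=d$ and put
\[ Q_x=\tau P_x,\qquad \tau=N^{-1/(2\ell+1)} . \]
This family depends only on the principal symbol of $P$ in the filtered calculus.

\section{The analytic index map}\label{sec:aind}

From now on $P$ is subelliptic. For a compact pair $(X,X_0)$ we construct a
homomorphism
\[ \mu\;\colon\;K^0(X\times M,X_0\times M)\to K^0(X,X_0). \]
A {\em cycle} consists of a graded Hermitian bundle $\GG\to X$ and two continuous
families $p,\beta$, parametrized by $X$, of smooth functions from $M$ to
${\rm End}\,\GG$. We require that $p$ is an even projection, that $\beta=p\beta p$ is
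odd and self-adjoint, and that $\beta$ is invertible on the range of $p$ over
$X_0\times M$. By smoothing along $M$, every class in the source of $\mu$ is
represented by a cycle. Two cycles represent the same class exactly when they become
homotopic after enlarging $\GG$ and adding cycles for which $\beta$ is invertible
everywhere.

Given a cycle and $s=tD$, put
\[ \HH=p\,(L^2(S)\otimes\GG),\qquad \QQ=p\,(\Dom D\otimes\GG),\qquad
A=p\,s\,p+\gamma_S\otimes\beta . \]
By Lemma \ref{lem:comm}, $\HH$ and $\QQ$ are Hilbert bundles over $X$, and
$A\colon\QQ\to\HH$ is norm continuous. It is odd for the product grading $\gamma$. We
write $A^\pm$ for its restriction to $\QQ^\pm$.

\begin{lemma}\label{lem:square}
The operator $A$ is self-adjoint on $\QQ$ and has compact resolvent. Suppose that
$\|[s,p]u\|+\|[s,\beta]u\|\le\eta\|u\|_s$ for all $u\in\Dom D\otimes\GG$, with
$\eta\le1$. Then for $u,v\in\QQ$,
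\begin{equation}\label{eq:square}
|\ang{Au,Av}-\ang{su,sv}-\ang{\beta u,\beta v}|\le C\eta\,\|u\|_s\|v\|_s ,
\end{equation}
where $C$ depends only on $\sup\|\beta\|$. The hypothesis remains true, with the same
$\eta$, when $t$ is decreased.
\end{lemma}
{\bf Proof.} The operator $psp+(1-p)s(1-p)$ differs from $s$ by $[[s,p],p]$, which is
symmetric and has relative bound zero. The first claim follows from the
Kato--Rellich theorem. For $u\in\QQ$,
\[ Au=su+(\gamma_S\otimes\beta)u-[s,p]u , \]
and the anticommutator of $s$ and $\gamma_S\otimes\beta$ is $-\gamma_S[s,\beta]$. This
gives (\ref{eq:square}). The last claim holds because $\lambda\|u\|_s\le\|u\|_{\lambda s}$
for $0<\lambda\le1$. \QED

By Lemma \ref{lem:comm} we can take $\eta=O(t^\epsilon)$. So for small $t$ the operator
$A$ is invertible wherever $\beta$ is invertible on all of $M$, in particular over
$X_0$. We define
\[ \mu[\GG,p,\beta]=\Index A^+\in K^0(X,X_0). \]
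This is independent of small $t$. It is additive and homotopy invariant, and it
vanishes if $\beta$ is invertible everywhere. So $\mu$ is well defined.

If $X$ is a point and $Z={\rm Range}\,p$ is a vector bundle on $M$, then $\mu[Z]$ is
the index of the twisted operator $P_Z=p(P\otimes1)p$. In particular
$\mu(1)=\Index P$.

The map $\mu$ is natural for maps of pairs. Through one point compactifications it
gives $\mu\colon K^0(X\times M)\to K^0(X)$ for locally compact $X$. It commutes with
pull-back by proper maps, and with extension by zero from open subsets. Moreover
\begin{equation}\label{eq:linear}
\mu(\alpha'\times\alpha)=\alpha'\times\mu(\alpha),\qquad
\alpha'\in K^0(Y),\quad \alpha\in K^0(X\times M).
\end{equation}
For compact $X$ and $Y$ this is seen by tensoring $\GG$ with a vector bundle on $Y$.
The general case follows because $K^0(Y\times X)$ injects into $K^0(Y^+\times X^+)$.

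We apply $\mu$ to one particular class. The submanifold
\[ \Delta=\{(x,\xi,z)\in T^*M\times M\;|\;z=x,\ \xi=0\} \]
has normal bundle $TM\otimes\CC$, by the identification
$(\dot x,\dot\xi,\dot z)\mapsto\dot x-\dot z+i\dot\xi$. Let
\[ \Theta\in K^0(T^*M\times M) \]
be its Thom class, extended by zero. Suppose that $y=y(x,z)\in T_xM$ vanishes for
$z=x$, and that $\partial_zy$ is positive definite there. The normal derivative of
$y-i\xi$ is then homotopic, through isomorphisms, to $-1$ times our identification.
So $\Theta$ is represented near $\Delta$ by
$\cl(y-i\xi)\colon\Lambda_x^{\rm ev}\to\Lambda_x^{\rm odd}$.

The next proposition contains all the analysis. It is proved in section
\ref{sec:tech}.

\begin{proposition}\label{prop:key}
Let $Q$ be the family {\rm (I)} or {\rm (II)}. For all sufficiently large $N$, the
operator $L_x$ is invertible for every $x\in M$, and $[\sigma_Q]=\mu(\Theta)$.
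\end{proposition}

\section{The topological index}\label{sec:tind}

\begin{theorem}\label{MAIN}
Let $P$ be a subelliptic differential operator on a closed manifold $M$, and let $Q$
be the family {\rm (I)}. If $P$ is a Rockland operator on a filtered manifold, $Q$
may also be the family {\rm (II)}. For all sufficiently large $N$ the elliptic
symbol $\sigma_Q$ is defined, its class in $K^0(T^*M)$ is independent of all choices
in its construction, and
\[ \Index P=\int_{T^*M}\Ch(\sigma_Q)\wedge\Td(M). \]
More generally, for every complex vector bundle $Z$ on $M$,
\[ \Index P_Z=\int_{T^*M}\Ch(\sigma_Q)\wedge\Ch(Z)\wedge\Td(M). \]
\end{theorem}
{\bf Proof.} By Proposition \ref{prop:key}, $[\sigma_Q]=\mu(\Theta)$. The right hand
side does not involve $Q$ or $N$, and it is unchanged by a homotopy of the metrics.

The three maps that make up $\Ind$ can be applied with the second factor $M$ as a
parameter space. This gives a $K^0(M)$-linear map
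\[ \Ind\times1\;\colon\;K^0(T^*M\times M)\to K^0(M). \]
Each of the three maps commutes with $\mu$. For extension by zero this is naturality,
and for the Bott isomorphism it is (\ref{eq:linear}). The Thom isomorphism is an
external product with a Thom class, followed by restriction to a closed subspace, so
it commutes with $\mu$ as well. Hence
\[ \Ind(\mu(\alpha))=\mu((\Ind\times1)\alpha),\qquad \alpha\in K^0(T^*M\times M). \]

By its definition, $\Theta$ is the image of $1\in K^0(M)$ under the push-forward of
[AS] for the family of embeddings $\{z\}\to M$, parametrized by $z\in M$.
Push-forward is transitive, and the family $\{z\}\to M\to\RR^q$ is deformed by
translations to the constant family $\{0\}\to\RR^q$. The latter gives the Bott class.
Therefore $(\Ind\times1)\Theta=1$.

Let $\alpha$ be the product of $\Theta$ with the pull-back of $Z$ from the second
factor. Then $(\Ind\times1)\alpha=[Z]$. Near $\Delta$ the pull-backs of $Z$ from the two
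factors are isomorphic, so (\ref{eq:linear}) and naturality give
$\mu(\alpha)=[Z]\cdot\mu(\Theta)$. We conclude that
\[ \Ind([Z]\cdot[\sigma_Q])=\mu[Z]=\Index P_Z . \]
\QED

\noindent{\bf Remark.} The formula is local. For fixed $N$, the projection onto $W_x$
is a smooth function of finitely many derivatives at $x$ of the coefficients of $P$,
the metrics and the connections. A Chern--Weil form for $\Ch(\sigma_Q)$, integrated
over the fibers of $T^*M$, therefore expresses $\Index P$ as the integral over $M$ of
a density that depends on a finite jet of these data.

\begin{corollary}
Let $P$ be a Rockland operator on a closed contact manifold, and let $Q$ be the
family {\rm (II)}. For large $N$,
\[ \Ch(\Psi[\sigma_H(P)])=\Ch(\sigma_Q)\in H^{\rm ev}_c(T^*M;\mathbb{Q}). \]
\end{corollary}
{\bf Proof.} The operator $P_Z$ has model operators $P_x\otimes1$. The map $\Psi$ is
$K^0(M)$-linear, since it comes from a deformation of bundles of groups over $M$. By
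[Er1] and Theorem \ref{MAIN}, the two classes have the same pairing with
$\Ch(Z)\wedge\Td(M)$ for every $Z$. These products span
$H^{\rm ev}(T^*M;\mathbb{Q})$, and Poincar\'e duality finishes the proof. \QED

\section{A technical result}\label{sec:tech}

It remains to prove Proposition \ref{prop:key}. We first give a criterion under which
the index of a family can be computed on a subbundle of finite rank.

\begin{lemma}\label{lem:galerkin}
Let $A\colon\QQ\to\HH$ be a norm continuous family over $X$ of odd self-adjoint
operators, with domains $\QQ$ and compact resolvents, such that $A^2\ge2$ over $X_0$.
Give $\QQ$ the inner product $\ang{u,v}_A=\ang{Au,Av}+\ang{u,v}$. Let $V\subset\QQ$ be
a graded subbundle of finite rank, and assume that
\[ \|u\|\le0.24\,\|u\|_A\qquad\text{whenever }\ang{u,V}_A=0 . \]
Let $L_V$ be the operator on $V$ that represents the form $L^A$ with respect to
$\ang{\,,}_A$. Then $|L_V|\ge0.04$, the operator $L_V$ is $\gamma$-definite over $X_0$,
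and $[L_V]=\Index A^+$.
\end{lemma}
{\bf Proof.} The operator $J=A-\gamma$ satisfies $J^2=A^2+1$, so it is unitary from
$\QQ$ to $\HH$. By (\ref{eq:form}), the form $L^A$ is represented on $\QQ$ by the
involution $L=-J^*\gamma J$. If $\iota\colon\QQ\to\HH$ is the inclusion, then
$-\gamma J=J\gamma+2\iota$. Thus
\[ L=\gamma+K,\qquad K=2J^*\iota,\qquad \|Ku\|_A=2\|u\| , \]
and $K$ is compact and self-adjoint. Over $X_0$, for $u\in\QQ^\pm$, we have
$\pm L^A(u)=\|Au\|^2-\|u\|^2\ge\frac13\|u\|_A^2$. So $L$ is $\gamma$-definite there.

We compute $[L]$. We have $\Neg(L)=J^*\HH^+$, and the composite
$\HH^+\to\Neg(L)\to\QQ^-$ is the adjoint of $A^-\colon\QQ^-\to\HH^+$. Hence
$[L]=-\Index A^-$. The homotopy $A-\lambda\gamma$, $0\le\lambda\le1$, is invertible over
$X_0$, and invertible everywhere for $\lambda=1$. It shows that
$\Index A^++\Index A^-=0$. So $[L]=\Index A^+$.

Let $\Pi$ be the orthogonal projection of $\QQ$ onto $V$. It commutes with $\gamma$.
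By hypothesis $\|K(1-\Pi)\|\le0.48$, and therefore $\|K-\Pi K\Pi\|\le0.96$. So every
operator on the segment from $L$ to
\[ \gamma+\Pi K\Pi=L_V\oplus\gamma|_{V^\perp} \]
has absolute value at least $0.04$. Over $X_0$ both endpoints are $\gamma$-definite,
and hence so is the segment. This gives $[L]=[L_V]$. \QED

Next we need two properties of the spaces $\PN$.

\begin{lemma}\label{lem:poly}
There is a constant $C$, independent of $N$, with the following properties.

{\rm (a)} $\|v\|_{H^m(B)}\le CN^{2m}\|v\|$ for $v\in\PN$.

{\rm (b)} If $e\in H^{m+1}$ is supported in $|y|\le3/4$, there is a $v\in\PN$ with
$\|e-v\|_{H^m(B)}\le CN^{-1}\|e\|_{H^{m+1}}$.
\end{lemma}
{\bf Proof.} For (a), iterate the Markov inequality
$\|\partial_jh\|_{L^2(B)}\le C(\deg h)^2\|h\|_{L^2(B)}$ for polynomials [Di]. For (b),
divide $e$ by $(1-|y|^2)^m$ and substitute $y_j=2\cos\varphi_j$. The substitution is
a local diffeomorphism over the closed unit ball. The result is a function on the
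torus, even in each variable, with $H^{m+1}$ norm at most $C\|e\|_{H^{m+1}}$. The part
of its Fourier series with frequencies of total size at most $N$ is a polynomial of
degree at most $N$ in $y$. The remainder is smaller by a factor $CN^{-1}$ in $H^m$.
Multiply back by $(1-|y|^2)^m$. \QED

We now choose a rescaled chart $z=\psi_x(y)$, $|y|<3$, and the parameter $t$ in
$s=tD$:
\begin{align*}
\text{(I)}\quad&\psi_x(y)=\exp_x(ry), &&t=r^a;\\
\text{(II)}\quad&\psi_x(y)=\exp_x(\delta_ry), &&t=\tau r^d .
\end{align*}
In case (II) the family $Q$ does not involve $r$, and we are free to choose $r$ very
small, depending on $N$. Sections over the chart are identified unitarily with
functions of $y$, by the identification of section \ref{sec:model} followed by the
unitary rescaling. Norms in $C^m$ and $H^q(B)$ refer to the variable $y$ unless $M$ is
indicated. All constants below are independent of $N$, $x$ and $\xi$.

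\begin{lemma}\label{lem:three}
There are numbers $\eta=\eta(N)$, tending to $0$ as $N\to\infty$, such that the
following hold.

{\rm (1)} $\|[s,f]u\|\le\eta\|f\|_{C^m}\|u\|_s$ for $u\in\Dom D$ and smooth $f$ with
compact support in $|y|<3$.

{\rm (2)} $\|w\|_{H^{m+1}(B)}\le\eta N\|w\|$ for $w$ in the spectral subspace of $s$
for the interval $[-100,100]$.

{\rm (3)} The coefficients of $s$ in the variable $y$ are bounded on $B$, and
$\|(s-D_x)v\|\le\eta\|v\|$ for $v\in\PN\otimes S_x$.
\end{lemma}
{\bf Proof.} {\em Case} (I). As a function on $M$, $f$ has $C^m$ norm at most
$Cr^{-m}\|f\|_{C^m}$. So Lemma \ref{lem:comm} gives (1), with the constant
$Cr^{a\epsilon-m}$. By (\ref{eq:nu}),
\[ \|w\|_{H^{m+1}(B)}\le C\|w\|_{H^{m+1}(M)}\le Ct^{-\nu}\|w\|
=Cr^{b-a\nu}N\|w\| , \]
which is (2). The coefficients of $s$ are $O(r^{a-m})$. By Taylor's theorem, the
coefficients of $tP-Q_x$ and their derivatives up to order $m$ are $O(r^{a+k+1-m})$ on
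$B$. Hence the coefficients of $s-D_x$ obey the same bound. Lemma \ref{lem:poly}(a)
now gives (3), with the constant $Cr^{a+k+1-m-2mb}$. All these exponents of $r$ are
positive.

{\em Case} (II). Fix finitely many generators $X$ for each $\FF^j$. By (E), the
operators $r^j\nabla_X$, written in the variable $y$, have coefficients that are smooth
up to $r=0$, and at $r=0$ they are invariant vector fields on $G_x$. If $R$ is a product
of the operators $\nabla_X$ of total weight $i$, then (\ref{eq:max}) and $t\le1$ give
\begin{equation}\label{eq:scaled}
r^i\|Ru\|\le C\,\tau^{-i/d}\,\|(1+s^2)^{i/2d}u\| .
\end{equation}
By the Leibniz rule, $[r^dD,f]$ is a finite sum of terms $\phi\,r^iR$, where
$i\le d-1$ and $\sup|\phi|\le C\|f\|_{C^m}$. So (\ref{eq:scaled}) gives (1), with the
constant $C\tau^{1/d}$.

The invariant vector fields span the tangent space of $G_x$ at every point. Therefore,
for small $r$, each $\partial_y^\alpha$ with $|\alpha|\le d+1$ is a combination on $B$,
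with uniformly bounded coefficients, of operators $r^iR$ with $i\le\ell(d+1)$. By
(\ref{eq:scaled}),
\[ \|w\|_{H^{m+1}(B)}\le C\tau^{-2\ell}\|w\|=C\tau N\|w\| . \]
This is (2). Finally, as $r\to0$ with $N$ fixed, the coefficients of $s$ converge to
those of $D_x$, uniformly on $B$ and in $x$. So (3) holds once $r$ is small enough. \QED

\noindent{\bf Proof of Proposition \ref{prop:key}.}
We take $(X,X_0)=(B^*M,S^*M)$. The symbols $O(\cdot)$ and $o(1)$ refer to
$N\to\infty$, uniformly on $X$.

\medskip
{\em Step 1: a cycle for $\Theta$.} Let $\GG^+=\Lambda^{\rm ev}$ and
$\GG^-=\Lambda^{\rm odd}\oplus\Lambda^{\rm ev}$. Fix smooth radial functions
$\phi_1,\phi_2$ of $y$, with values in $[0,1]$, such that $\phi_1=1$ for $|y|\le2$ and
$\phi_1=0$ for $|y|\ge5/2$, while $\phi_2=0$ for $|y|\le1$ and $\phi_2=1$ for $|y|\ge2$.
Define
\[ \beta^+=10\,\bigl(\phi_1\cl(y-i\xi),\,\phi_2\bigr)\;\colon\;\GG^+\to\GG^- , \]
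and extend it by the constant $10\,(0,1)$ outside the chart. Put
$\beta=\beta^++(\beta^+)^*$. For $|y|\le1$ let $p$ be the projection onto
$\Lambda=\Lambda^{\rm ev}\oplus\Lambda^{\rm odd}$, and for $z\ne x$ let it be the
projection onto $\GG^+\oplus{\rm Range}\,\beta^+$. The two definitions agree on the
overlap. On the range of $p$,
\[ \beta^2=100\,\bigl(\phi_1^2(|y|^2+|\xi|^2)+\phi_2^2\bigr). \]
So $\beta^2\ge25$ outside $\{|y|<1/2\}$, and $\beta^2\ge100$ over $X_0$. The operator
$\beta$ is invertible off $\Delta$, and it equals $10\cl(y-i\xi)$ near $\Delta$. Hence
this cycle represents $\Theta$.

As functions of $y$, the matrices $p$ and $\beta$ do not depend on $N$, and they are
constant for $|y|\ge5/2$. By (1), the estimate (\ref{eq:square}) holds with an error
$O(\eta)$, for the chosen $t$ and for all smaller values. For large $N$ it follows that
$A^2\ge2$ over $X_0$ for all these values. Thus
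\[ \mu(\Theta)=\Index A^+ \]
for the chosen $t$. The elements of $V_x$ are $H^m$ sections supported in $|y|\le1$,
and they depend continuously on $x$ in $H^m$. So $V$ is a graded subbundle of $\QQ$.

\medskip
{\em Step 2: the hypothesis of Lemma \ref{lem:galerkin}.} Let $u\in\QQ$ satisfy
$\|u\|_A=1$ and $\ang{u,V}_A=0$. By (\ref{eq:square}),
\[ \|u\|_s^2+\|\beta u\|^2=1+O(\eta). \]
Fix a smooth radial function $\chi(y)$, with values in $[0,1]$, equal to $1$ for
$|y|\le1/2$ and supported in $|y|\le3/4$. Fix a continuous function $g\colon\RR\to[0,1]$,
equal to $1$ on $[-50,50]$ and supported in $[-100,100]$. Put
\[ u_1=\chi u,\qquad e=\chi\,g(s)^2u_1 . \]
Both take values in $S\otimes\Lambda_x$ and are supported in $|y|\le3/4$. So they lie in
$\QQ$, and by (1) their $s$-norms are bounded.

By (2), $\|e\|_{H^{m+1}(B)}=O(\eta N)$. Lemma \ref{lem:poly}(b) gives a $v\in V$ with
$\|e-v\|_{H^m(B)}=O(\eta)$. Since $s$ has bounded coefficients on $B$, also
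$\|e-v\|_A=O(\eta)$. As $u$ is orthogonal to $v$,
\begin{equation}\label{eq:small}
\ang{u,e}_A=O(\eta).
\end{equation}

We evaluate the same inner product in a second way. By (1) and the identity
\[ [(s\pm i)^{-1},\beta]=-(s\pm i)^{-1}[s,\beta](s\pm i)^{-1}, \]
these commutators have norm $O(\eta)$. The function $g^2$ is a uniform limit of
polynomials in $(\lambda\pm i)^{-1}$, so $\|[g(s)^2,\beta]\|=o(1)$. Using this, and
$\|[s,\chi]w\|=O(\eta)\|w\|_s$, we find
\begin{align*}
\ang{u,e}&=\|g(s)u_1\|^2,\\
\ang{su,se}&=\|s\,g(s)u_1\|^2+O(\eta),\\
\ang{\beta u,\beta e}&=\|g(s)\beta u_1\|^2+o(1).
\end{align*}
By (\ref{eq:square}) the sum of the left hand sides is $\ang{u,e}_A+O(\eta)$. The three
main terms on the right are nonnegative, so (\ref{eq:small}) implies
$\|g(s)u_1\|=o(1)$. Therefore
\begin{align*}
\|u\|&\le\|(1-\chi)u\|+\|(1-g(s))u_1\|+\|g(s)u_1\|\\
&\le\tfrac15\|\beta u\|+\tfrac1{50}\|su_1\|+o(1)\;\le\;0.22+o(1).
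\end{align*}
For large $N$, Lemma \ref{lem:galerkin} applies and gives
\[ \mu(\Theta)=[L_V],\qquad |L_V|\ge0.04 . \]

\medskip
{\em Step 3: passage to the model operators.} For $v\in V_x$,
\[ Av=sv+10\,(\gamma_S\otimes\cl(y-i\xi))\,v . \]
By (3), this differs from $(A_x+10c(\xi))v$ by at most $\eta\|v\|$ in norm. So the
Hermitian forms of $L_V$ and $L_{x,\xi}$ differ by $O(\eta)\|v\|_A^2$. For large $N$, the
segment between these two forms consists of nondegenerate forms. Over $X_0$ both
endpoints are $\gamma$-definite, by Lemmas \ref{lem:galerkin} and \ref{lem:symbol}, and
hence so is the segment. Taking $\xi=0$, we see that $L_x$ is invertible for every $x$.
Finally, by Lemma \ref{lem:symbol},
\[ \mu(\Theta)=[L_V]=[L_{x,\xi}]=[\sigma_Q]. \]
\QED

\chapter*{References}
\addcontentsline{toc}{chapter}{References}
\newcommand{\rf}[1]{\par\smallskip\noindent\hangindent1em[#1]\ }

\rf{AMY} I.\ Androulidakis, O.\ Mohsen and R.\ Yuncken, {\sl A pseudodifferential
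calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture},
arXiv:2201.12060.

\rf{AS} M.\ F.\ Atiyah and I.\ M.\ Singer, {\sl The index of elliptic operators I, III,
IV}, Ann.\ of Math.\ 87 (1968), 484--530, 546--604; 93 (1971), 119--138.

\rf{BE} P.\ Baum and E.\ van Erp, {\sl $K$-homology and index theory on contact
manifolds}, Acta Math.\ 213 (2014), 1--48.

\rf{BG} R.\ Beals and P.\ Greiner, {\sl Calculus on Heisenberg Manifolds}, Annals of
Mathematics Studies 119, Princeton, 1988.

\rf{Di} Z.\ Ditzian, {\sl Multivariate Bernstein and Markov inequalities},
J.\ Approx.\ Theory 70 (1992), 273--283.

\rf{Er1} E.\ van Erp, {\sl The Atiyah--Singer index formula for subelliptic operators on
contact manifolds, Part I}, Ann.\ of Math.\ 171 (2010), 1647--1681; arXiv:0804.2490.

\rf{Er2} E.\ van Erp, {\sl The Atiyah--Singer index formula for subelliptic operators on
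contact manifolds, Part II}, Ann.\ of Math.\ 171 (2010), 1683--1706.

\rf{EY} E.\ van Erp and R.\ Yuncken, {\sl On the tangent groupoid of a filtered
manifold}, Bull.\ London Math.\ Soc.\ 49 (2017), 1000--1012.

\rf{Fr} M.\ Fries, {\sl Relative $K$-homology of higher-order differential operators},
arXiv:2308.01977.

\rf{GE1} A.\ Gorokhovsky and E.\ van Erp, {\sl The Heisenberg calculus, index theory and
cyclic (co)homology}, arXiv:2010.02884.

\rf{GE2} A.\ Gorokhovsky and E.\ van Erp, {\sl An equivariant index theorem for the
Heisenberg calculus}, arXiv:2611.31538.

\rf{GK} M.\ Goffeng and A.\ Kuzmin, {\sl Index theory of hypoelliptic operators on Carnot
manifolds}, arXiv:2203.04717.

\rf{He} E.\ Heinz, {\sl Beitr\"age zur St\"orungstheorie der Spektralzerlegung},
Math.\ Ann.\ 123 (1951), 415--438.

\rf{Ho1} L.\ H\"ormander, {\sl The Analysis of Linear Partial Differential Operators II,
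III}, Springer, 1983, 1985.

\rf{Ho2} L.\ H\"ormander, {\sl On the index of pseudodifferential operators}, Elliptische
Differentialgleichungen II, Akademie-Verlag, Berlin, 1971, 127--146.

\rf{Ka1} G.\ Kasparov, {\sl Equivariant $KK$-theory and the Novikov conjecture},
Invent.\ Math.\ 91 (1988), 147--201.

\rf{Ka2} G.\ Kasparov, {\sl Coarse pseudo-differential calculus and index theory on
manifolds with a tangent Lie structure}, arXiv:2409.19002.

\rf{Kd} J.\ Kaad, {\sl Spectral localizers in $KK$-theory}, arXiv:2508.08668.

\rf{LS} T.\ Loring and H.\ Schulz-Baldes, {\sl Finite volume calculation of $K$-theory
invariants}, arXiv:1701.07455.

\rf{Mo1} O.\ Mohsen, {\sl Index theorem for inhomogeneous hypoelliptic differential
operators}, arXiv:2001.00488.

\rf{Mo2} O.\ Mohsen, {\sl On the index of maximally hypoelliptic differential operators},
arXiv:2201.13049.

\rf{SB} H.\ Schulz-Baldes, {\sl Spectral localizer for unbounded topological
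Hamiltonians}, arXiv:2610.34138.

\rf{Se} G.\ Segal, {\sl Fredholm complexes}, Quart.\ J.\ Math.\ Oxford 21 (1970),
385--402.

\end{document}
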